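\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nota}{Notation}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rW}{\mathring{W}^1_2}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1)}}
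\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Square roots of Stokes operators]{Kato's square root problem for Stokes systems with measurable coefficients on rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kato's square root property for the Stokes operator with bounded measurable complex coefficients and the no-slip condition on every open set in $\mathbb{R}^d$, $d\ge2$, in which the divergence equation is locally solvable. Half space, bounded and exterior Lipschitz domains, and all uniform domains are of this kind. For elliptic systems with the Dirichlet condition, the same proof gives the square root property on an arbitrary open set, with constants independent of the set.
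\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper concerns the operator generated by the Stokes system
\begin{equation}\label{stokes}
\left\{
\begin{aligned}
&\cL u+\nabla p=f,\quad \divg u=0 &&\text{in }\,\Omega,\\
&u=0 &&\text{on }\,\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega$ is an open set in $\bR^d$, $d\ge2$, and
\[
\cL u=-D_\alpha(A^{\alpha\beta}D_\beta u).
\]
Repeated Greek indices are summed. The $A^{\alpha\beta}$ are measurable functions on $\Omega$ with values in the complex $N\times N$ matrices, and $N=d$ in \eqref{stokes}. We write
\[
\fa(u,\phi)=\int_\Omega A^{\alpha\beta}D_\beta u\cdot\overline{D_\alpha\phi}\,dx
\]
and assume that, for some $\lambda\in(0,1)$,
\begin{equation}\label{ell}
|A^{\alpha\beta}|\le\lambda^{-1},\qquad \re\fa(u,u)\ge\lambda\int_\Omega|Du|^2\,dx\quad\text{for all }\,u\in\rW(\Omega)^N .
\end{equation}
No symmetry or continuity of the coefficients is required.

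The restriction of $\fa$ to divergence free fields defines a maximal accretive operator $S$. Kato's square root problem \cite{Kato} asks whether the domain of $S^{1/2}$ is the domain of the form. By Lions \cite{Lions}, this decides which initial values give a solution of the nonstationary system with a square integrable time derivative. The answer is yes for Hermitian forms, and no for abstract sectorial forms \cite{Mc72}.

For elliptic equations and systems in $\bR^d$, the problem was solved by Auscher--Hofmann--Lacey--McIntosh--Tchamitchian \cite{AHLMT} and in \cite{AHMT}. Boundary conditions were treated by Auscher--Tchamitchian \cite{AT} on strongly Lipschitz domains, and then under weaker hypotheses in \cite{AKM,EHT}. The most general theorem that we know is due to Bechtel--Egert--Haller-Dintelmann \cite{BEH}. For the Dirichlet condition it requires an Ahlfors--David regular boundary.

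For the Stokes system, the pressure destroys the exponential off-diagonal decay of the resolvent on which these works rest. Haardt--Tolksdorf \cite{HT} overcame this in $\Omega=\bR^d$ by means of polynomial decay estimates. To our knowledge, the problem has remained open in the presence of a boundary, even for half space.

Our aim is to prove the square root property in two settings:
\begin{itemize}
\item[i)] for the Stokes system, on every open set in which the divergence equation is locally solvable (Theorem \ref{MA}), in particular on every uniform domain (Theorem \ref{MB});
\item[ii)] for elliptic systems with the Dirichlet condition, on every open set (Theorem \ref{MC}).
\end{itemize}
In neither case is the complement of $\Omega$ assumed to be thick, so Hardy's inequality with the distance to the boundary may fail.

Our treatment of the pressure is taken from Choi--Yang \cite{CY}. They constructed Green functions for \eqref{stokes} with measurable coefficients by controlling the pressure of approximate solutions through test fields that solve the divergence equation. This was the only way in which the geometry entered their existence theorem; see \cite[Lemmas 3.4 and 4.4, Assumption 10.1]{CY}. We apply that idea, at all scales, to the test functions of a $T(b)$ argument.

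Two further points are needed. First, we do not estimate the kernel of the resolvent. We measure instead, cube by cube, the distance from $u$ to local approximate solutions whose divergence is smooth at the scale of the cube. This class is stable under cutoff, and the square sum of the distances controls the resolvent. Second, constants are not local solutions near $\partial\Omega$. They produce a term which is absent in $\bR^d$, and we bound it by an induction over trees of cubes in which capacity takes the place of Lebesgue measure.

The stopping time argument and the sectorial decomposition in Step 2 of Section \ref{S5} are those of \cite{AHLMT}. Lemma \ref{Lbeta} is a form of Dorronsoro's theorem \cite{Do}, and Lemma \ref{Lwolff} is modelled on Wolff's inequality \cite{HW}. The truncation in Step 5 is Maz'ya's \cite{Ma}. Gluing local solutions by a partition of unity is familiar from numerical analysis \cite{MB}.

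Section \ref{S2} contains the statements, and Section \ref{S3} some auxiliary lemmas. In Section \ref{S4} we introduce the local distances and state the main estimate, which is proved in Section \ref{S5}. The theorems are deduced in Sections \ref{S6} and \ref{S7}.

\begin{nota}
The relation $A\lesssim B$ means $A\le CB$, where $C$ depends only on $d$, $N$, $\lambda$ and, for the Stokes system, the constant $C_0$ in Assumption \ref{ASS}. We write $A\approx B$ if $A\lesssim B\lesssim A$.
\end{nota}

\section{Main results}\label{S2}

We put $K=\bR^d\setminus\Omega$. The space $\rW(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $W^1_2(\Omega)$, and its elements are extended by zero to $\bR^d$. The norms of $L_2(E)$ and $L_2(\bR^d)$ are denoted by $\|\cdot\|_E$ and $\|\cdot\|$. A function given only on $\Omega$ is understood to vanish on $K$. The inner product of $L_2(\Omega)$ is $(\cdot,\cdot)$.

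\begin{definition}[The operators]\label{Dop}
Let $N=d$, let $\cV=\{u\in\rW(\Omega)^d:\divg u=0\}$, and let $\cH$ be the closure of $\cV$ in $L_2(\Omega)^d$. The \emph{Stokes operator} $S$ in $\cH$ is defined as follows: $u\in\dom S$ and $Su=f$ if and only if $u\in\cV$, $f\in\cH$, and
\[
\fa(u,\phi)=(f,\phi)\quad\text{for all }\,\phi\in\cV .
\]
For any $N\ge1$, the \emph{Dirichlet operator} $L$ is defined in the same way, with $\rW(\Omega)^N$ and $L_2(\Omega)^N$ in place of $\cV$ and $\cH$.
\end{definition}

Both operators are injective and m-sectorial, so they have maximal accretive square roots. For the Stokes operator we need the following condition on $\Omega$.

\begin{assumption}\label{ASS}
There are $R_0\in(0,\infty]$ and $C_0\ge1$ with the following property. If $x\in\bR^d$, $0<r<R_0$, and $g\in L_2(\Omega)$ vanishes outside $B_r(x)$ and has integral zero, then there is $y\in\rW(\Omega)^d$, vanishing outside $B_{C_0r}(x)$, such that
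\[
\divg y=g,\qquad \|Dy\|\le C_0\|g\| .
\]
\end{assumption}

\begin{theorem}\label{MA}
Suppose that \eqref{ell} and Assumption \ref{ASS} hold. Then $\dom S^{1/2}=\cV$ and
\[
\|S^{1/2}u\|+R_0^{-1}\|u\|\approx\|Du\|+R_0^{-1}\|u\|\quad\text{for all }\,u\in\cV .
\]
In particular, $\|S^{1/2}u\|\approx\|Du\|$ if $R_0=\infty$.
\end{theorem}

The next theorem supplies examples.

\begin{theorem}\label{MB}
Let $\Omega$ be connected, $a\ge1$, and $R\in(0,\infty]$. Suppose that any $x,z\in\Omega$ with $|x-z|<R$ can be joined by a curve $\gamma:[0,l]\to\Omega$, parametrized by arc length, such that
\[
l\le a|x-z|,\qquad \min\{s,l-s\}\le a\dist(\gamma(s),K)\quad\text{for }\,0\le s\le l .
\]
Then Assumption \ref{ASS} holds with $R_0=R/(4a)$ and $C_0=C_0(d,a)$.
\end{theorem}

The case $R=\infty$ is that of uniform domains. It includes $\bR^d$, the region above a Lipschitz graph, bounded and exterior Lipschitz domains, and NTA domains such as the snowflake. For elliptic systems we need no hypothesis on $\Omega$.

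\begin{theorem}\label{MC}
Let $\Omega$ be an arbitrary open set in $\bR^d$, and suppose that \eqref{ell} holds. Then $\dom L^{1/2}=\rW(\Omega)^N$ and
\[
\|L^{1/2}u\|\approx\|Du\|\quad\text{for all }\,u\in\rW(\Omega)^N,
\]
with constants depending only on $d$, $N$, and $\lambda$.
\end{theorem}

\begin{corollary}\label{MD}
Under the hypotheses of Theorem \ref{MA}, let $u_0\in\cH$ and $u(t)=e^{-tS}u_0$. Then $\partial_tu\in L_2((0,\infty)\times\Omega)^d$ if and only if $u_0\in\cV$.
\end{corollary}

\begin{remark}
Assumption \ref{ASS} is used only through Lemma \ref{Ldiv}. We do not know whether Theorem \ref{MA} is true without it.
\end{remark}

Theorems \ref{MA} and \ref{MC} are proved together, with the help of a parameter $\sigma$. If $\sigma=1$, we are in the setting of Theorem \ref{MA}. If $\sigma=0$, we put $R_0=\infty$, $\cV=\rW(\Omega)^N$, $\cH=L_2(\Omega)^N$, and $S=L$, and we drop every term or condition that involves the divergence.

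\section{Auxiliary lemmas}\label{S3}

For $t>0$ we set
\[
\|w\|_{1,t}^2=\|Dw\|^2+t^{-2}\|w\|^2 .
\]
Let $J_t=(1-t^2\Delta)^{-1}$ be the resolvent of the Neumann Laplacian in $\Omega$. Thus $J_tq\in W^1_2(\Omega)$ is determined by
\begin{equation}\label{neu}
(J_tq,\psi)+t^2(DJ_tq,D\psi)=(q,\psi)\quad\text{for all }\,\psi\in W^1_2(\Omega).
\end{equation}
By the spectral theorem,
\begin{equation}\label{neusq}
\|J_tq\|\le\|q\|,\qquad t\|DJ_tq\|\le\|q\|,\qquad \sum_{t\in2^{\mathbb Z}}t^2\|DJ_tq\|^2\lesssim\|q\|^2 .
\end{equation}

\begin{lemma}\label{Ldiv}
Let Assumption \ref{ASS} hold, and let $0<t<R_0$.
\begin{itemize}
\item[$(a)$] For $F\in\rW(\Omega)^d$ there is $y\in\rW(\Omega)^d$ with
\[
\divg y=\divg F,\qquad \|y\|_{1,t}\lesssim\|\divg F\|+t^{-1}\|F\| .
\]
\item[$(b)$] For $\psi\in L_2(\Omega)$ there is $y\in\rW(\Omega)^d$ with
\[
\divg y=\psi-J_t\psi\ \text{ in }\,\Omega,\qquad \|y\|_{1,t}\lesssim\|\psi\| .
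\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $k=\divg F$ in case $(a)$. In case $(b)$, put $k=\psi-J_t\psi$ and $F=-t^2DJ_t\psi$. In both cases
\[
\int_\Omega(k\eta+F\cdot D\eta)\,dx=0\quad\text{for all }\,\eta\in C^\infty_c(\bR^d).
\]
Take a smooth partition of unity $\{\eta_j\}$, with $|D\eta_j|\lesssim t^{-1}$, subordinate to balls of radius $t$ whose centers form a lattice of spacing comparable to $t$. The functions $g_j=k\eta_j+F\cdot D\eta_j$ have integral zero and add up to $k$. Let $y_j$ be the field given by Assumption \ref{ASS} for $g_j$. Poincar\'e's inequality gives $\|y_j\|_{1,t}\lesssim\|g_j\|$, and the supports of the $y_j$ have bounded overlap. Hence $y=\sum_jy_j$ satisfies $\divg y=k$ and $\|y\|_{1,t}\lesssim\|k\|+t^{-1}\|F\|$. In case $(b)$ we finish by \eqref{neusq}.
\end{proof}

\begin{nota}
A dyadic cube $Q$ has side length $\ell(Q)$, center $x_Q$, and parent $\hat Q$. The open concentric cube of side length $k\ell(Q)$ is $kQ$, and $(f)_Q$ is the average of $f$ over $Q$. We fix two powers of two $\ell_-\le\ell_+<R_0$ and let $\cD$ be the set of dyadic cubes with $\ell_-\le\ell(Q)\le\ell_+$. Sums over cubes run over $\cD$. No constant depends on $\ell_\pm$.
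\end{nota}

We recall Carleson's lemma. Suppose that $a_Q\ge0$ and $\sum_{Q\subset Q_0}a_Q\le\Gamma|Q_0|$ for all $Q_0\in\cD$. Then, for any numbers $F_Q\ge0$ and any $g\in L_2(\bR^d)$,
\begin{equation}\label{carl}
\sum_Qa_QF_Q\le\Gamma\int_{\bR^d}\sup_{Q\ni x}F_Q\,dx,\qquad \sum_Qa_Q(|g|)_Q^2\lesssim\Gamma\|g\|^2 .
\end{equation}
The divergence theorem and the trace inequality give
\begin{equation}\label{trace}
|Q|\,|(Df)_Q|^2\lesssim\ell(Q)^{-2}\|f\|_Q^2+\ell(Q)^{-1}\|f\|_Q\|Df\|_Q .
\end{equation}

\begin{lemma}\label{Lbeta}
For $f\in W^1_2(\bR^d)$, let
\[
\beta_Q(f)=\ell(Q)^{-1}\big\|f-(f)_Q-(Df)_Q(x-x_Q)\big\|_{5Q}.
\]
Then $\sum_Q\beta_Q(f)^2\lesssim\|Df\|^2$.
\end{lemma}

\begin{proof}
Let $f=\sum_jf_j$ be a Littlewood--Paley decomposition, where $f_j$ has frequencies of size $2^j$. Two applications of Poincar\'e's inequality give $\beta_Q(f_j)\lesssim\ell(Q)\|D^2f_j\|_{5Q}$. We use this when $\ell(Q)\le2^{-j}$, and \eqref{trace} otherwise, and obtain
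\[
\sum_{\ell(Q)=2^{-k}}\beta_Q(f_j)^2\lesssim2^{-|j-k|}\|Df_j\|^2 .
\]
Since $\beta_Q$ is a seminorm, Minkowski's and Young's inequalities complete the proof.
\end{proof}

We now measure the size of $K$ near a cube. Call a real, compactly supported Lipschitz function $w$ a \emph{cutoff for $Q$} if $w=1$ in a neighborhood of $K\cap\overline{5Q}$. Define
\begin{gather*}
\capa(Q)=\inf\big\{\|w\|_{1,\ell(Q)}^2:\ w\text{ is a cutoff for }Q\big\},\\
c(Q)=\frac{\capa(Q)}{\ell(Q)^{d-2}},\qquad \rho(Q)=\frac{c(Q)}{\ell(Q)},\qquad W(Q)=c(Q)\capa(Q)=\rho(Q)^2|Q| .
\end{gather*}
By mollification, smooth cutoffs give the same infimum. A cutoff for $Q$ is also a cutoff for each subcube. Clearly
\begin{equation}\label{capel}
c(Q)\lesssim1,\qquad \capa(Q)\le4\capa(\hat Q).
\end{equation}
The following substitute for Hardy's inequality holds in every open set.

\begin{lemma}\label{Lhardy}
If $u\in\rW(\Omega)^N$, then $\sum_QW(Q)(|u|)_Q^2\lesssim\|Du\|^2$.
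\end{lemma}

\begin{proof}
Put $U=|u|\in\rW(\Omega)$. Let $G_t=(1-t^2\Delta)^{-1}$ in $\bR^d$, and let $G_t^\Omega$ be the corresponding Dirichlet resolvent in $\Omega$. By the weak maximum principle, $G_t-G_t^\Omega$ preserves positivity. The function $Y_t=(G_t-G_t^\Omega)G_tU$ satisfies
\[
\|Y_t\|\lesssim\|U-G_tU\|+\|U-G_t^\Omega U\| .
\]
The spectral theorem for the two Laplacians therefore gives
\begin{equation}\label{Ysq}
\sum_{t\in2^{\mathbb Z}}t^{-2}\|Y_t\|^2\lesssim\|DU\|^2 .
\end{equation}

Fix $Q$, and put $t=\ell(Q)$, $\phi=G_t\chi_Q$, and $\phi_0=G_t^\Omega\chi_Q$. The kernel of $G_t$ is positive and radially decreasing. Hence $\phi\ge c_0(d)>0$ on $6Q$, and $G_tU\gtrsim(U)_Q\chi_Q$. Since $\phi-\phi_0$ is orthogonal to $\rW(\Omega)$ for the norm $\|\cdot\|_{1,t}$, we obtain
\[
\int_QY_t\,dx\gtrsim(U)_Q\int_Q(\phi-\phi_0)\,dx=(U)_Q\,t^2\|\phi-\phi_0\|_{1,t}^2 .
\]
Let $\phi_n\in C_c^\infty(\Omega)$ converge to $\phi_0$ in $W^1_2$. Let $\zeta\in C^\infty_c(6Q)$ equal one near $\overline{5Q}$, with $|\zeta|+t|D\zeta|\lesssim1$. Then $\zeta\min\{1,(\phi-\phi_n)_+/c_0\}$ is a cutoff for $Q$, so that $\capa(Q)\lesssim\|\phi-\phi_0\|_{1,t}^2$. It follows that $c(Q)(U)_Q\lesssim(Y_t)_Q$, and thus
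\[
W(Q)(U)_Q^2\lesssim t^{-2}\|Y_t\|_Q^2 .
\]
We sum over $Q$ and use \eqref{Ysq}.
\end{proof}

\begin{lemma}\label{Lwolff}
Let $0\le g\in L_2(\bR^d)$, $\theta_Q\in[0,1]$, and $\Theta>0$. Then
\[
\sum_Q\theta_Q\,\rho(Q)\int_Qg\,dx\lesssim\Theta\sum_Q\theta_Q^{3/2}W(Q)+\Theta^{-1}\|g\|^2 .
\]
\end{lemma}

\begin{proof}
For $\mu>0$, let $\cF_\mu=\{Q\in\cD:\mu<\rho(Q)\le2\mu\}$. We first show that
\begin{equation}\label{pack}
\sum_{Q\in\cF_\mu,\,Q\subset Q_0}|Q|\lesssim|Q_0|\quad\text{for all }\,Q_0\in\cD .
\end{equation}
The cubes of $\cF_\mu$ with $c(Q)>1/16$ satisfy $\ell(Q)\approx\mu^{-1}$, so their contribution is $\lesssim|Q_0|$. Let $\cF'$ consist of the other cubes of $\cF_\mu$, and let $\Gamma'$ be the best constant in \eqref{pack} for $\cF'$. It is finite because $\cD$ has finitely many generations. By passing to maximal cubes, we may compute $\Gamma'$ using only $Q_0\in\cF'$.

For such a cube, choose a cutoff $w$ with $\|w\|^2_{1,\ell(Q_0)}\le2\capa(Q_0)$. Then $\|w\|^2\le|Q_0|/8$. The subcubes with $|(w)_Q|>1/2$ therefore cover at most half of $Q_0$, and they contribute at most $\Gamma'|Q_0|/2$. Suppose that $Q\subset Q_0$ and $|(w)_Q|\le1/2$. With $\zeta$ as in the previous proof, $\zeta(w-(w)_Q)/(1-(w)_Q)$ is a cutoff for $Q$. Poincar\'e's inequality gives $\capa(Q)\lesssim\|Dw\|_{6Q}^2$. Since $\mu|Q|\le\ell(Q)\capa(Q)$ on $\cF_\mu$, these cubes contribute at most a constant times
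\[
\mu^{-1}\sum_{j\ge0}2^{-j}\ell(Q_0)\|Dw\|^2\lesssim\mu^{-1}\ell(Q_0)\capa(Q_0)\lesssim|Q_0| .
\]
Thus $\Gamma'\le C+\Gamma'/2$, and \eqref{pack} follows.

In the sum to be estimated, the cubes with $(g)_Q\le\Theta\theta_Q^{1/2}\rho(Q)$ contribute at most $\Theta\sum_Q\theta_Q^{3/2}W(Q)$. Among the other cubes, consider those with $2^{-i-1}<\theta_Q\le2^{-i}$, where $i\ge0$. Let $g^*$ be the dyadic maximal function of $g$. By \eqref{pack} and \eqref{carl}, these cubes contribute at most a constant times
\[
2^{-i}\sum_{\mu\in2^{\mathbb Z}}\mu\int_{\{g^*>\Theta2^{-(i+1)/2}\mu\}}g^*\,dx\lesssim2^{-i/2}\Theta^{-1}\|g^*\|^2\lesssim2^{-i/2}\Theta^{-1}\|g\|^2 .
\]
Summation over $i$ finishes the proof.
\end{proof}

\section{Approximation by local solutions}\label{S4}

The expression $D\divg\phi$ is always taken in $\Omega$. Let
\[
X=\{\phi\in\rW(\Omega)^N:\divg\phi\in W^1_2(\Omega)\},\qquad [\phi]_t^2=\|\phi\|_{1,t}^2+\sigma t^2\|D\divg\phi\|^2 .
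\]
Then $X$ is a Hilbert space for each norm $[\,\cdot\,]_t$, and it contains $\cV$. Unlike $\cV$, it is stable under multiplication by $\zeta\in C_c^\infty(\bR^d)$, because $\divg(\zeta\phi)=\zeta\divg\phi+D\zeta\cdot\phi$.

\begin{definition}[Distance to local solutions]\label{Dex}
Let $Q\in\cD$ and $\ell=\ell(Q)$. For $v\in W^1_2(5Q)^N$ such that $\zeta v\in X$ for all $\zeta\in C^\infty_c(5Q)$, set
\[
\cR_Q(v)=\sigma\ell\|D\divg v\|_{5Q}+\sup_\phi|\fa(v,\phi)| .
\]
The supremum is over all $\phi\in X$ with compact support in $5Q$ and $[\phi]_\ell\le1$. We say that $v$ is \emph{admissible for $Q$} if $\cR_Q(v)<\infty$. For $f\in L_2(5Q)^N$, set
\[
E_Q(f)=\inf\big\{\ell^{-1}\|f-v\|_{5Q}+\cR_Q(v):\ v\text{ is admissible for }Q\big\}.
\]
\end{definition}

The functional $E_Q$ is a seminorm. The choice $v=0$ shows that
\begin{equation}\label{triv}
E_Q(f)\le\ell(Q)^{-1}\|f\|_{5Q}.
\end{equation}

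\begin{lemma}\label{Lglue}
Let $u\in\cV$, let $\ell\in[\ell_-,\ell_+]$ be a power of two, and let $\ell/2<t\le\ell$. Then
\[
t^{-2}\big\|u-(1+t^2S)^{-1}u\big\|^2\lesssim\sum_{\ell(Q)=\ell}E_Q(u)^2 .
\]
\end{lemma}

\begin{proof}
All cubes in this proof have side length $\ell$. Choose admissible fields $v_Q$, and put
\[
\epsilon_Q=\ell^{-1}\|u-v_Q\|_{5Q}+\cR_Q(v_Q),\qquad \epsilon^2=\sum_Q\epsilon_Q^2 .
\]
It suffices to bound the left-hand side by $C\epsilon^2$ whenever $\epsilon<\infty$.

Write $Q\sim P$ if the closures of $Q$ and $P$ meet. In that case $3P\subset5Q$. Put $z=v_Q-v_P$. Take a real $\zeta\in C^\infty_c(3P)$ with $\zeta=1$ on $2P$ and $|D^k\zeta|\lesssim\ell^{-k}$ for $k\le2$. The product rule gives
\begin{align*}
|\fa(\zeta z,\zeta z)-\fa(z,\zeta^2z)|&\lesssim\ell^{-1}\|z\|_{3P}\big(\|D(\zeta z)\|+\ell^{-1}\|z\|_{3P}\big),\\
[\zeta^2z]_\ell&\lesssim\|D(\zeta z)\|+\ell^{-1}\|z\|_{3P}+\sigma\ell\|D\divg z\|_{3P}.
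\end{align*}
Moreover, $|\fa(z,\zeta^2z)|\le(\epsilon_Q+\epsilon_P)[\zeta^2z]_\ell$. By \eqref{ell} and Young's inequality, we get the Caccioppoli estimate
\begin{equation}\label{cacc}
\ell^{-1}\|z\|_{2P}+\|Dz\|_{2P}+\sigma\ell\|D\divg z\|_{2P}\lesssim\epsilon_Q+\epsilon_P .
\end{equation}
The same argument with $z=v_P$ gives $\|Dv_P\|_{2P}\lesssim\epsilon_P+\ell^{-1}\|u\|_{5P}$.

Let $\eta_Q\in C^\infty_c(2Q)$ be a partition of unity with $|D^k\eta_Q|\lesssim\ell^{-k}$ for $k\le2$, and put $v=\sum_Q\eta_Qv_Q$. The last estimate shows that $v\in\rW(\Omega)^N$. On $2P$ we have
\[
v-v_P=\sum_{Q\sim P}\eta_Q(v_Q-v_P),
\]
so \eqref{cacc} holds for $z=v-v_P$ with $\sum_{Q\sim P}\epsilon_Q$ on the right. Hence $v\in X$ and
\begin{equation}\label{gl1}
\ell^{-1}\|v-u\|+\sigma\ell\|D\divg v\|\lesssim\epsilon .
\end{equation}
For $\phi\in X$ we have $\sum_P[\eta_P\phi]_\ell^2\lesssim[\phi]_\ell^2$, and therefore
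\begin{equation}\label{gl2}
|\fa(v,\phi)|\le\sum_P\big(|\fa(v_P,\eta_P\phi)|+|\fa(v-v_P,\eta_P\phi)|\big)\lesssim\epsilon[\phi]_\ell .
\end{equation}

If $\sigma=0$, put $y=0$. If $\sigma=1$, then $\divg u=0$, and \eqref{gl1} gives
\[
\|\divg v\|^2=-(v-u,D\divg v)\lesssim\epsilon^2 .
\]
Lemma \ref{Ldiv} $(a)$, with $F=v-u$, provides $y\in\rW(\Omega)^d$ with $\divg y=\divg v$ and $\|y\|_{1,\ell}\lesssim\epsilon$. In both cases $\tilde v=v-y\in\cV$.

Finally, let $e=(1+t^2S)^{-1}u-\tilde v$. Since $e\in\cV$, we have $[e]_\ell=\|e\|_{1,\ell}$ and
\[
t^{-2}\|e\|^2+\fa(e,e)=t^{-2}(u-\tilde v,e)-\fa(\tilde v,e).
\]
By \eqref{gl1} and \eqref{gl2}, the right-hand side has modulus $\lesssim\epsilon\|e\|_{1,\ell}$. Thus $\|e\|_{1,\ell}\lesssim\epsilon$. Together with $\|u-\tilde v\|\lesssim\ell\epsilon$, this proves the lemma.
\end{proof}

We next construct test functions. Their pressure is estimated by the method of \cite{CY}.

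\begin{lemma}\label{Ltest}
Let $Q_0\in\cD$ and $0<s\le\ell(Q_0)$. Let $w$ be a smooth cutoff for $Q_0$, and let $f\in C^\infty(\bR^d)^N$ be constant or compactly supported. Put
\[
\cM=\|wf\|_{1,s}+\|Df\|+s\|D^2f\| .
\]
Then there is $h\in W^1_2(\bR^d)^N$ such that $b=f+h$ satisfies
\[
\|h\|_{1,s}\lesssim\cM,\qquad \sum_{Q\subset Q_0}E_Q(b)^2\lesssim\frac{\ell(Q_0)^2}{s^2}\,\cM^2 .
\]
\end{lemma}

\begin{proof}
If $\sigma=0$, put $h_1=-wf$. If $\sigma=1$, apply Lemma \ref{Ldiv} $(b)$ with $t=s$ to the restriction $\psi$ of $\divg(wf)$ to $\Omega$, and put $h_1=-wf+y$. Then $\divg h_1=-J_s\psi$ in $\Omega$. In both cases $[h_1]_s\lesssim\cM$.

By the Lax--Milgram theorem in $X$, there is $h\in h_1+X$ with $[h]_s\lesssim\cM$ such that $b=f+h$ solves
\begin{equation}\label{beq}
\fa(b,\phi)+\sigma s^2(D\divg b,D\divg\phi)+s^{-2}(h,\phi)=0\quad\text{for all }\,\phi\in X .
\end{equation}
We have $b-(1-w)f\in\rW(\Omega)^N$, and $1-w$ vanishes near $K\cap\overline{5Q_0}$. Hence $b$ is admissible for every $Q\subset Q_0$.

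Let $\sigma=1$, and consider the functional $\Lambda(\psi)=s^2(D\divg b,D\psi)$ on $W^1_2(\Omega)$. Given $\psi\in W^1_2(\Omega)$, take $y$ from Lemma \ref{Ldiv} $(b)$ with $t=s$. Then $y\in X$, so it may be used in \eqref{beq}. This gives
\[
\Lambda(\psi)=\Lambda(\divg y)+\Lambda(J_s\psi)=-\fa(b,y)-s^{-2}(h,y)+\Lambda(J_s\psi),
\]
and so $|\Lambda(\psi)|\lesssim\cM\|\psi\|$ by \eqref{neusq}. Thus $\Lambda(\psi)=(q,\psi)$ for some $q\in L_2(\Omega)$ with $\|q\|\lesssim\cM$. For $\phi\in X$ and $t>0$, it follows from \eqref{neu} that
\[
\Lambda(\divg\phi)=-(DJ_tq,\phi)+t^2(DJ_tq,D\divg\phi).
\]
If $\sigma=0$, put $q=0$.

We insert the last identity into \eqref{beq}. For $Q\subset Q_0$ and $t=\ell(Q)$, we obtain
\[
E_Q(b)\le\cR_Q(b)\lesssim\sigma t\|D\divg b\|_{5Q}+t\|DJ_tq\|_{5Q}+ts^{-2}\|h\|_{5Q}.
\]
It remains to square, to sum over $Q$, and to use \eqref{neusq}.
\end{proof}

The main estimate of the paper is the following.

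\begin{proposition}\label{Pmain}
For every $u\in\rW(\Omega)^N$,
\[
\sum_QE_Q(u)^2\lesssim\|u\|_{1,\ell_+}^2 .
\]
\end{proposition}

\section{Proof of Proposition \ref{Pmain}}\label{S5}

Let $e_1,\ldots,e_N$ be the standard basis of $\bC^N$, regarded as constant functions. Matrices carry the Euclidean inner product $\langle\cdot,\cdot\rangle$. Define
\[
\kappa_Q^2=\sum_{j=1}^NE_Q(e_j)^2,\qquad \gamma_Q=\max_{\xi\in\bC^{N\times d},\,|\xi|=1}E_Q\big(\xi(x-x_Q)\big).
\]
By \eqref{triv},
\begin{gather}
\kappa_Q^2\lesssim\ell(Q)^{d-2},\qquad \gamma_Q^2\lesssim|Q|,\label{kg}\\
E_Q(f)\le\kappa_Q|(f)_Q|+\gamma_Q|(Df)_Q|+\beta_Q(f).\label{princ}
\end{gather}
Let $\delta\in(0,1)$ be a small number, to be fixed at the end of Step 2. Until then, no constant depends on $\delta$. We call $Q$ \emph{thin} if $c(Q)\le\delta$, and \emph{thick} otherwise. Put
\[
a_Q=\gamma_Q^2+\ell(Q)^2\kappa_Q^2,\qquad \Gamma=\sup_{Q_0\in\cD}\frac1{|Q_0|}\sum_{Q\subset Q_0,\ Q\text{ thin}}a_Q .
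\]
By \eqref{kg}, $\Gamma<\infty$, since $\cD$ has finitely many generations. We abbreviate $\ell_0=\ell(Q_0)$.

\step{1} We claim that for every $Q_0\in\cD$ there is $Z\in W^1_2(\bR^d)^{N\times N}$ such that
\begin{equation}\label{Zest}
\|Z\|_{1,\ell_0}^2\lesssim\capa(Q_0),\qquad \sum_{\substack{Q\subset Q_0,\ Q\text{ thin}\\ |(Z)_Q|\le1/2}}\kappa_Q^2\lesssim(1+\Gamma)\capa(Q_0).
\end{equation}

Suppose that $\capa(Q_0)>0$, and choose a smooth cutoff $w$ with $\|w\|_{1,\ell_0}^2\le2\capa(Q_0)$. Lemma \ref{Ltest}, with $s=\ell_0$ and $f=e_j$, gives $b^j=e_j+h^j$ with $\cM^2\le2\capa(Q_0)$. Let $Z$ be the matrix with columns $h^j$. We write $e_j=b^j-h^j$ and apply \eqref{princ} to $h^j$. This yields
\[
\kappa_Q\le\Big(\sum_jE_Q(b^j)^2\Big)^{1/2}+\kappa_Q|(Z)_Q|+\gamma_Q|(DZ)_Q|+\beta_Q(Z).
\]
If $|(Z)_Q|\le1/2$, the second term is absorbed. Now \eqref{Zest} follows from Lemma \ref{Ltest}, \eqref{carl}, and Lemma \ref{Lbeta}.

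If $\capa(Q_0)=0$, then $\cM$ can be made arbitrarily small. Since $E_Q(e_j)\le E_Q(b^j)+\ell(Q)^{-1}\|h^j\|$, we get $\kappa_Q=0$ for all $Q\subset Q_0$. In this case we take $Z=0$.

\step{2} We show that $\Gamma\lesssim1$ if $\delta$ is small.

Let $Q_0$ be thin, and let $\xi\in\bC^{N\times d}$ with $|\xi|=1$. Choose $f\in C_c^\infty(6Q_0)^N$ with $f=\xi(x-x_{Q_0})$ on $Q_0$ and $|D^kf|\lesssim\ell_0^{1-k}$ for $k\le2$. Choose a smooth cutoff $w$ with $\|w\|_{1,\ell_0}^2\le2\delta\ell_0^{d-2}$. We apply Lemma \ref{Ltest} with $s=\varepsilon\ell_0$, where $0<\varepsilon<1$. If $\delta\le\varepsilon^2$, then $\cM^2\lesssim|Q_0|$. Hence
\[
\|h\|^2\lesssim\varepsilon^2\ell_0^2|Q_0|,\qquad \|Dh\|^2\lesssim|Q_0|,
\]
and \eqref{trace} gives $|(Dh)_{Q_0}|^2\lesssim\varepsilon$. We fix $\varepsilon$ so that $|(Dh)_{Q_0}|\le1/4$. Then $b=f+h$ satisfies
\begin{equation}\label{bprop}
\re\langle(Db)_{Q_0},\xi\rangle\ge\frac34,\qquad \|b\|_{1,\ell_0}^2+\sum_{Q\subset Q_0}E_Q(b)^2\lesssim|Q_0| .
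\end{equation}

Let $Z$ be as in Step 1, and let $M\ge1$. Call a cube $Q\in\cD$, $Q\subset Q_0$, \emph{bad} if at least one of the following holds:
\[
\re\langle(Db)_Q,\xi\rangle<\tfrac12,\qquad |(Db)_Q|>M,\qquad |(b)_Q|>M\ell_0,\qquad |(Z)_Q|>\tfrac12 .
\]
Let $F$ be the union of the cubes with the first property. Decomposing $F$ into maximal cubes and using \eqref{bprop}, we find
\[
\tfrac34|Q_0|\le\tfrac12|F|+C|Q_0\setminus F|^{1/2}|Q_0|^{1/2}.
\]
Thus $|Q_0\setminus F|\ge2\tau_0|Q_0|$ with $\tau_0\gtrsim1$. By \eqref{bprop} and \eqref{Zest}, the cubes with one of the other three properties cover a set of measure at most $C(M^{-2}+\delta)|Q_0|$. We fix $M$, and require $\delta$ to be so small that this is at most $\tau_0|Q_0|$. The bad cubes then cover a set of measure at most $(1-\tau_0)|Q_0|$. Let $\cG$ be the family of thin subcubes of $Q_0$ that are not contained in a bad cube.

By the Hahn--Banach theorem, each $Q$ has a unit matrix $\xi_Q$ such that
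\[
\gamma_Q|\langle\xi',\xi_Q\rangle|\le E_Q\big(\xi'(x-x_Q)\big)\quad\text{for all }\,\xi'\in\bC^{N\times d}.
\]
Let $\cF(\xi)$ be the set of thin cubes with $|\xi_Q-\xi|\le1/(4M)$. If $Q\in\cG\cap\cF(\xi)$, then $|\langle(Db)_Q,\xi_Q\rangle|\ge1/4$, and so
\[
\tfrac14\gamma_Q\le E_Q\big((Db)_Q(x-x_Q)\big)\le E_Q(b)+M\ell_0\kappa_Q+\beta_Q(b).
\]
By \eqref{bprop}, \eqref{Zest}, and Lemma \ref{Lbeta},
\begin{equation}\label{saw}
\sum_{Q\in\cG\cap\cF(\xi)}a_Q\lesssim|Q_0|+\ell_0^2(1+\Gamma)\capa(Q_0)\lesssim(1+\delta\Gamma)|Q_0| .
\end{equation}

Define $\Gamma(\xi)$ in the same way as $\Gamma$, but with the sum restricted to $\cF(\xi)$. By passing to maximal thin subcubes, we may take the supremum over thin $Q_0$ only. We use \eqref{saw} on $\cG$, and the definition of $\Gamma(\xi)$ in each maximal bad cube. This gives
\[
\Gamma(\xi)\le C(1+\delta\Gamma)+(1-\tau_0)\Gamma(\xi),
\]
that is, $\Gamma(\xi)\lesssim1+\delta\Gamma$. Summation over a finite $1/(4M)$-net of unit matrices $\xi$ yields $\Gamma\lesssim1+\delta\Gamma$.

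We now fix $\delta$ so small that $\Gamma\lesssim1$. By \eqref{Zest}, we can also arrange that $|(Z)_{Q_0}|\le1/4$ for every thin $Q_0$. From \eqref{kg} we get
\begin{equation}\label{thick}
\kappa_Q^2\lesssim\ell(Q)^{d-2}\lesssim W(Q)\lesssim\capa(Q)\quad\text{if $Q$ is thick}.
\end{equation}

\step{3} A \emph{tree} with top $Q_0$ is a family $\cT\subset\cD$ of subcubes of $Q_0$ that contains $Q_0$ and, together with any $Q$, all dyadic cubes between $Q$ and $Q_0$. We claim that there are constants $C_1,C_2\lesssim1$ such that every tree satisfies
\begin{equation}\label{tree}
\sum_{Q\in\cT}\kappa_Q^2\le C_1\Big(\capa(Q_0)+C_2\sum_{Q\in\cT}W(Q)\Big).
\end{equation}
We argue by induction on the number of cubes. For $P\in\cT\setminus\{Q_0\}$, the family $\cT_P=\{Q\in\cT:Q\subset P\}$ is a smaller tree, so \eqref{tree} holds for it.

Suppose that $Q_0$ is thick. Then $\kappa_{Q_0}^2\le C_1\capa(Q_0)$ if $C_1$ is large. By \eqref{capel}, the capacities of the children of $Q_0$ add up to at most $2^{d+2}\delta^{-1}W(Q_0)$. Adding \eqref{tree} over the children in $\cT$ proves the claim, provided that $C_2\ge2^{d+2}\delta^{-1}$.

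Suppose that $Q_0$ is thin, and take $Z$ from Step 1. For $Q\in\cT$, put
\[
I(Q)=\sum_{Q\subset P\subsetneq Q_0}|(Z)_P-(Z)_{\hat P}|,\qquad \omega(Q)=\big(1-4I(Q)\big)_+^3 .
\]
Then $\omega(Q_0)=1$, and $\omega(Q)>0$ implies $|(Z)_Q|\le1/2$. Write $\Sigma=\sum_{Q\in\cT}\omega(Q)W(Q)$. By \eqref{Zest} and \eqref{thick},
\begin{equation}\label{t1}
\sum_{Q\in\cT}\omega(Q)\kappa_Q^2\le C_3\big(\capa(Q_0)+\Sigma\big).
\end{equation}
For $P\in\cT\setminus\{Q_0\}$, let $\omega'(P)=\omega(\hat P)-\omega(P)$. The mean value theorem and Poincar\'e's inequality give
\[
0\le\omega'(P)\lesssim\omega(\hat P)^{2/3}\,\ell(\hat P)\,(|DZ|)_{\hat P}.
\]
We use \eqref{capel}, and then Lemma \ref{Lwolff} with $g=|DZ|$ and with $\theta_Q=\omega(Q)^{2/3}$ on $\cT$ and $\theta_Q=0$ elsewhere. This yields
\[
\sum_P\omega'(P)\capa(P)\lesssim\sum_{Q\in\cT}\omega(Q)^{2/3}\rho(Q)\int_Q|DZ|\,dx\lesssim\Theta\Sigma+\Theta^{-1}\capa(Q_0).
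\]
For a suitable $\Theta$, we conclude that
\begin{equation}\label{t2}
\sum_P\omega'(P)\capa(P)\le\tfrac12\capa(Q_0)+C_4\Sigma .
\end{equation}
The constants $C_3$ and $C_4$ do not depend on $C_1$ or $C_2$.

For $Q\in\cT$ we have $1-\omega(Q)=\sum_{Q\subset P\subsetneq Q_0}\omega'(P)$. Hence, by \eqref{t1}, the induction hypothesis, and \eqref{t2},
\begin{align*}
\sum_{Q\in\cT}\kappa_Q^2&=\sum_{Q\in\cT}\omega(Q)\kappa_Q^2+\sum_P\omega'(P)\sum_{Q\in\cT_P}\kappa_Q^2\\
&\le\Big(C_3+\frac{C_1}2\Big)\capa(Q_0)+(C_3+C_1C_4)\Sigma+C_1C_2\sum_{Q\in\cT}(1-\omega(Q))W(Q).
\end{align*}
If $C_1\ge2C_3$ and $C_2\ge C_4+1$, this gives \eqref{tree}.

\step{4} Let $\varphi\in\rW(\Omega)$ with $0\le\varphi\le1$. We prove that
\begin{equation}\label{weak}
\sum_{(\varphi)_Q\ge1/2}\kappa_Q^2\lesssim\|\varphi\|_{1,\ell_+}^2 .
\end{equation}

For $1/4<\tau<1/2$, the family $\{Q\in\cD:(\varphi)_Q>\tau\}$ is a disjoint union of trees. The top $Q$ of each of them either has side length $\ell_+$ or satisfies $(\varphi)_{\hat Q}\le\tau<(\varphi)_Q$. In the first case, $\capa(Q)\lesssim\ell_+^{-2}\|\varphi\|_Q^2$. Therefore \eqref{tree} and Lemma \ref{Lhardy} give
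\[
\sum_{(\varphi)_Q\ge1/2}\kappa_Q^2\lesssim\|\varphi\|_{1,\ell_+}^2+\sum_{\substack{\ell(Q)<\ell_+\\ (\varphi)_{\hat Q}\le\tau<(\varphi)_Q}}\capa(Q).
\]
We integrate in $\tau$. A cube $Q$ occurs in the last sum only if $(\varphi)_{\hat Q}>2^{-d-2}$. It does so for a set of $\tau$ of length at most $|(\varphi)_Q-(\varphi)_{\hat Q}|\lesssim\ell(\hat Q)(|D\varphi|)_{\hat Q}$. By \eqref{capel} and Lemmas \ref{Lwolff} and \ref{Lhardy}, the integral of the last sum is bounded by a constant times
\[
\sum_{(\varphi)_P>2^{-d-2}}\rho(P)\int_P|D\varphi|\,dx\lesssim\sum_{(\varphi)_P>2^{-d-2}}W(P)+\|D\varphi\|^2\lesssim\|D\varphi\|^2 .
\]
This proves \eqref{weak}.

\step{5} Let $u\in\rW(\Omega)^N$. For $j\in\mathbb Z$, put $\varphi_j=\min\{1,(2^{-j}|u|-1)_+\}\in\rW(\Omega)$. Then
\[
\sum_j4^j\|\varphi_j\|_{1,\ell_+}^2\lesssim\|u\|_{1,\ell_+}^2 .
\]
Let $m_Q$ be a median of $|u|$ on $Q$. If $m_Q\ge2^{j+1}$, then $(\varphi_j)_Q\ge1/2$. Since $m_Q^2\lesssim\sum_{2^{j+1}\le m_Q}4^j$, it follows from \eqref{weak} that
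\[
\sum_Q\kappa_Q^2m_Q^2\lesssim\|u\|_{1,\ell_+}^2 .
\]
Poincar\'e's inequality gives $|(u)_Q|\le m_Q+C\ell(Q)(|Du|)_Q$. By \eqref{princ}, \eqref{carl}, Step 2, and Lemma \ref{Lbeta},
\[
\sum_{Q\text{ thin}}E_Q(u)^2\lesssim\sum_Q\kappa_Q^2m_Q^2+\sum_{Q\text{ thin}}a_Q(|Du|)_Q^2+\sum_Q\beta_Q(u)^2\lesssim\|u\|_{1,\ell_+}^2 .
\]

Let $Q$ be thick. An affine function has $L_2(5Q)$-norm at most $C|Q|^{-1/2}$ times its $L_1(Q)$-norm. Hence \eqref{triv} and \eqref{thick} give
\[
E_Q(u)^2\le\ell(Q)^{-2}\|u\|_{5Q}^2\lesssim\beta_Q(u)^2+\ell(Q)^{d-2}(|u|)_Q^2\lesssim\beta_Q(u)^2+W(Q)(|u|)_Q^2 .
\]
By Lemmas \ref{Lbeta} and \ref{Lhardy}, the sum over thick cubes is $\lesssim\|Du\|^2$. Proposition \ref{Pmain} is proved. \qed

\section{Proof of Theorems \ref{MA} and \ref{MC}}\label{S6}

We use McIntosh's quadratic estimates \cite{Mc86}; see also \cite[Chapter 7]{Ha}. They state that an injective m-sectorial operator $S$ in a Hilbert space $\cH$ satisfies
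\begin{equation}\label{mc}
\int_0^\infty\|\Psi(\tau S)f\|^2\,\frac{d\tau}\tau\approx\|f\|^2\quad\text{for all }\,f\in\cH,
\end{equation}
both for $\Psi(z)=z^{1/2}(1+z)^{-1}$ and for $\Psi(z)=z^{1/2}e^{-z}$. For the first function the constants are absolute.

\step{1} Let $u\in\dom S$. Taking $f=S^{1/2}u$ and $\tau=t^2$ in \eqref{mc}, we get
\[
\|S^{1/2}u\|^2\approx\int_0^\infty\big\|u-(1+t^2S)^{-1}u\big\|^2\,\frac{dt}{t^3}.
\]
The resolvent is a contraction, so the integral over $t>\ell_+$ is $\lesssim\ell_+^{-2}\|u\|^2$. By Lemma \ref{Lglue} and Proposition \ref{Pmain}, the integral over $\ell_-<t\le\ell_+$ is $\lesssim\|u\|^2_{1,\ell_+}$. Let $\ell_-\to0$. Choose $\ell_+\in[R_0/2,R_0)$ if $R_0<\infty$, and let $\ell_+\to\infty$ otherwise. We obtain
\begin{equation}\label{upper}
\|S^{1/2}u\|\lesssim\|Du\|+R_0^{-1}\|u\| .
\end{equation}
Since $\dom S$ is dense in $\cV$ and $S^{1/2}$ is closed, $\cV\subset\dom S^{1/2}$ and \eqref{upper} holds on $\cV$. The adjoint coefficients also satisfy \eqref{ell}, so the same is true for $S^*$.

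\step{2} We finish with the duality argument of \cite{Lions}. For $u\in\dom S$,
\[
\lambda\|Du\|^2\le\re(Su,u)=\re\big(S^{1/2}u,(S^*)^{1/2}u\big)\lesssim\|S^{1/2}u\|\big(\|Du\|+R_0^{-1}\|u\|\big).
\]
Thus $\|Du\|\lesssim\|S^{1/2}u\|+R_0^{-1}\|u\|$. Since $\dom S$ is a core for $S^{1/2}$, we conclude that $\dom S^{1/2}\subset\cV$ and that this inequality holds on $\dom S^{1/2}$. The case $\sigma=1$ is Theorem \ref{MA}, and the case $\sigma=0$ is Theorem \ref{MC}. \qed

\begin{proof}[Proof of Corollary \ref{MD}]
If $u_0\in\dom S^{1/2}$, then \eqref{mc} with the second function gives
\[
\int_0^\infty\|\partial_tu\|^2\,dt\approx\|S^{1/2}u_0\|^2 .
\]
Conversely, suppose that the integral is finite. Applying this estimate to $u(t)$ in place of $u_0$, we see that $S^{1/2}u(t)$ stays bounded as $t\to0$. The graph of $S^{1/2}$ is weakly closed, so $u_0\in\dom S^{1/2}$. Now use Theorem \ref{MA}.
\end{proof}

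\section{Proof of Theorem \ref{MB}}\label{S7}

A bounded domain $U$ is a John domain with constant $a'$ if every point can be joined to a fixed center by a curve $\gamma$, parametrized by arc length, with $s\le a'\dist(\gamma(s),\partial U)$. For such a domain and any $g\in L_2(U)$ with integral zero, there is $y\in\rW(U)^d$ with
\[
\divg y=g,\qquad \|Dy\|_U\le C(d,a')\|g\|_U ;
\]
see \cite{ADM,DRS}. Let $0<r<R/(4a)$, and suppose that $B=B_r(x)$ meets $\Omega$. It suffices to find a John domain $U$ with
\begin{equation}\label{john}
\Omega\cap B\subset U\subset\Omega\cap B_{Cr}(x),
\end{equation}
where $C$ and the John constant depend only on $a$.

Put $r'=\min\{r,\diam\Omega/3\}$ and fix $z_1\in\Omega\cap B$. Since $\Omega$ is connected, there is $z_2\in\Omega$ with $|z_1-z_2|=r'$. Let $x_0$ be the midpoint of a curve joining $z_1$ to $z_2$ as in the hypothesis. Then
\[
\dist(x_0,K)\ge\frac{r'}{2a},\qquad |z-x_0|\le4ar'<R\quad\text{for all }\,z\in\Omega\cap B .
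\]
Join each $z\in\Omega\cap B$ to $x_0$ by a curve $\gamma_z$ as in the hypothesis. Its length $l$ is at most $4a^2r'$. For $s\le l/2$ we have $\dist(\gamma_z(s),K)\ge s/a$. For $s\ge l/2$ we have
\[
\dist(\gamma_z(s),K)\ge\max\Big\{\frac{l-s}a,\ \frac{r'}{2a}-(l-s)\Big\}\ge\frac{r'}{4a^2}.
\]
Hence the $\frac12$-Lipschitz function $\varrho(p)=\frac12\min\{\dist(p,K),r'\}$ satisfies $s\le32a^4\varrho(\gamma_z(s))$ for all $s$.

Let $U$ be the union of the balls $B_{\varrho(p)}(p)$, where $p$ runs over all the curves $\gamma_z$. Then \eqref{john} holds. Join a point of $B_{\varrho(p)}(p)$, $p=\gamma_z(s_0)$, first radially to $p$ and then along $\gamma_z$ to $x_0$. On the radial part, the distance to $\partial U$ is at least the length travelled. At $\gamma_z(s)$, the distance to $\partial U$ is at least $\varrho(\gamma_z(s))$, while the length travelled is at most
\[
\varrho(p)+s-s_0\le\varrho(\gamma_z(s))+\tfrac32s\le(1+48a^4)\varrho(\gamma_z(s)).
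\]
Thus $U$ is a John domain with constant $1+48a^4$, and Theorem \ref{MB} follows. \qed

\end{document}
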